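\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\oF}{\overline{F}}
\newcommand{\oX}{\overline{X}}
\newcommand{\oR}{\overline{R}}

\title{Constant cycle curves and compact moduli of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

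\begin{document}

\begin{abstract}
We prove the conjecture of Alexeev and Engel that a canonical choice of
polarizing divisor on K3 surfaces is {\it recognizable} whenever it is a
constant cycle curve. In particular, the flex divisor extends to all Kulikov
surfaces and gives a semitoroidal compactification of $F_{2d}$. We also show
that $F_{2d}$ has, for every $d$, a compactification by stable pairs whose
normalization is {\it toroidal}. The divisor is the sum of all rational curves
up to a sufficiently large degree.
\end{abstract}
\maketitle

\section{Introduction}

Let $F_{2d}$ be the moduli space of complex K3 surfaces $X$ with ADE
singularities and a primitive polarization $L$ of degree $2d$. A {\it canonical
choice of polarizing divisor} is a member $R$ of a fixed multiple of $|L|$,
varying algebraically over a dense open subset of $F_{2d}$. The stable limits of
the pairs $(X,\epsilon R)$ form a projective variety $\oF_{2d}^R$. Alexeev and
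Engel call $R$ {\it recognizable} if its limit on a Kulikov surface does not
depend on the smoothing. They prove that the normalization of $\oF_{2d}^R$ is then
the semitoroidal compactification attached to a semifan $\fF_R$
\cite[Thm.~1]{AE23}.

Recognizability has been established case by case: in degree $2$ \cite{AET}, for
elliptic K3 surfaces \cite{ABE}, for fixed curves of nonsymplectic automorphisms
\cite{AEH}, and for the sum $R_{\rm rc}$ of the rational curves in $|L|$
\cite[Thm.~2]{AE23}. For the {\it flex divisor} $R_{\rm flex}$, the locus of points
which are the entire base locus of a pencil in $|L|$, only the first step was
known: it extends over the interior of $F_{2d}$ \cite[Thm.~1.1]{AE21}. That proof
uses that $R_{\rm flex}$ is a {\it constant cycle curve} \cite{Huy14}, meaning that
all of its points have the same class in ${\rm CH}_0(X)$. Conjecture 1.2 of
\cite{AE21} predicts that this property alone implies recognizability. Our first
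theorem confirms it.

\begin{theorem}\label{thm:rec}
Let $R$ be a canonical choice of polarizing divisor for $F_{2d}$, or more
generally for a moduli space $F_M$ of lattice-polarized K3 surfaces. If $R$ is a
constant cycle curve, then $R$ is recognizable.
\end{theorem}

\begin{corollary}\label{cor:flex}
For all $d$, the flex divisor is recognizable, and the normalization of
$\oF_{2d}^{R_{\rm flex}}$ is semitoroidal.
\end{corollary}

The mechanism is the following. A $2$-chain with boundary on a constant cycle
curve has the same period as a rational $2$-cycle. If the limit of $R$ could
move inside a fixed Kulikov surface, one of these relative periods would move
with it, while the absolute periods would not.

The motivation given in \cite{AE21} for studying such divisors is to find modular
{\it toroidal} compactifications. Recognizability is not enough for this: the
semifan of the flex divisor in degree $2$ is not a fan \cite{AET}. Toroidal stable
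pair compactifications exist for elliptic K3 surfaces \cite{ABE}, but to our
knowledge it was open whether they exist for $F_{2d}$. Theorem \ref{thm:rec}
provides enough recognizable divisors to settle this. On a very general $(X,L)$, put
$$R_{\leq n}:=\sum_{k=1}^n\ \sum_{\substack{C\in |kL|\\ \textrm{integral, rational}}}C.$$
The sum is finite, and it is a constant cycle curve by \cite{BV}. So $R_{\leq n}$
is recognizable.

\begin{theorem}\label{thm:tor}
For every $d$ there is an integer $n_0$ with the following property. If $R$ is
recognizable and its support contains $R_{\leq n_0}$, then $\fF_R$ is a fan.
In particular, for $n\geq n_0$ and $R=R_{\leq n}$ or $R_{\rm flex}+R_{\leq n}$,
the normalization of $\oF_{2d}^R$ is a toroidal compactification of $F_{2d}$.
\end{theorem}

We do not compute $n_0$ or the fan. Instead, we show that each Heegner divisor in
a certain class forces a wall in $\fF_R$ once $n$ is large, and that finitely many
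orbits of such walls cut the positive cone into finitely generated pieces.

Section \ref{sec:rec} proves Theorem \ref{thm:rec}. Section \ref{sec:walls}
introduces the walls and studies the elliptic K3 surfaces lying over them.
Section \ref{sec:tor} proves Theorem \ref{thm:tor}.

\section{Recognizability}\label{sec:rec}

We follow \cite{AE23} for Kulikov models and $M$-quasipolarizations. Let $R$ be a
canonical choice of polarizing divisor, defined over a dense open subset $U$ of
the moduli space.

\begin{definition}[\cite{AE23}]
The divisor $R$ is {\it recognizable} if every $M$-quasipolarized Kulikov surface
$X_0$, of Type I, II or III, carries a divisor $R_0$ such that for each
$M$-quasipolarized smoothing $X\to (C,0)$ with $C\setminus 0$ mapping to $U$, the
flat limit of $R_t$ is $R_0$, up to ${\rm Aut}^0(X_0)$.
\end{definition}

\begin{definition}
Let $S$ be a polydisc with coordinates $t,s_1,\dots,s_m$. A {\it Kulikov family} is
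a proper map $\pi\colon\cX\to S$ from a complex manifold with trivial canonical
bundle, such that the fibers over $S^*:=\{t\neq 0\}$ are smooth projective K3
surfaces, and $\cX$ has local coordinates $y_1,y_2,y_3,s_1,\dots,s_m$ in which
$t=y_1\cdots y_r$ with $r\leq 3$.
\end{definition}

We write $\omega=(\omega_s)$ for a generator of
$\Omega^2_{\cX/S}(\log)=\omega_{\cX/S}$, and we shrink $S$ freely. The first lemma
is Mumford's argument \cite{Mum}, applied to chains.

\begin{lemma}\label{lem:rational}
Let $X$ be a smooth projective K3 surface with holomorphic $2$-form $\omega$, and
let $g\colon T\to X$ be a map from a smooth connected projective curve onto a
constant cycle curve. If $\gamma$ is a $1$-cycle on $T$ and $\Theta$ is a $2$-chain
on $X$ with $\partial\Theta=g_*\gamma$, then
$\int_\Theta\omega=\int_\alpha\omega$ for some $\alpha\in H_2(X,\Q)$.
\end{lemma}

\begin{proof}
Fix $x\in g(T)$. By \cite{BS}, for some $N>0$ the cycle
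$N({\rm graph}(g)-T\times x)$ is rationally equivalent to a cycle lying in finitely
many fibers of $T\times X\to T$. So there are smooth projective surfaces $Y_i$, and
morphisms $p_i,q_i,f_i$ from $Y_i$ to $T,X,\bP^1$, such that
$$\textstyle\sum_i (p_i,q_i)_*{\rm div}(f_i)=N({\rm graph}(g)-T\times x)$$
over the complement $T^\circ$ of a finite set. Shrinking $T^\circ$, we may discard
the $Y_i$ which do not dominate $T\times\bP^1$, and assume the others are finite over
$T^\circ\times \bP^1$. Since $g^*\omega=0$, we may move $\gamma$ to a piecewise real
analytic cycle in $T^\circ$. The chain
$$\textstyle\Theta':=\sum_i (q_i)_*(p_i,f_i)^*(\gamma\times[0,\infty]),$$
suitably oriented, has boundary $Ng_*\gamma$. The trace of $q_i^*\omega$ is a
holomorphic $2$-form on $T\times\bP^1$, hence zero. So $\int_{\Theta'}\omega=0$, and
we take $\alpha=\Theta-\Theta'/N$.
\end{proof}

\begin{lemma}\label{lem:annulus}
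Let $\mathcal Y\to S$ be a holomorphic submersion of relative dimension $r$, and
$g\colon A\to Y_0$ a holomorphic map from an annulus. After shrinking $A$ and $S$,
there is a ball $\mathbb B\subset \C^r$ and a holomorphic map
$G\colon A\times \mathbb B\times S\to\mathcal Y$ over $S$ such that $G(a,0,0)=g(a)$ and
each $G(a,\cdot,\cdot)$ is an open embedding.
\end{lemma}

\begin{proof}
The graph of $g$ has a Stein neighborhood in $A\times\mathcal Y$ \cite{Siu}, and
$g^*T_{\mathcal Y/S}$ is trivial. On this neighborhood, choose holomorphic vector
fields tangent to the slices $\{a\}\times\mathcal Y$: first $r$ vertical fields framing
$g^*T_{\mathcal Y/S}$, then lifts of the coordinate fields of $S$. Compose their
flows.
\end{proof}

Let $\cX\to S$ be a Kulikov family and $\iota\colon A\times S\to\cX$ a holomorphic map
over $S$, with image in the smooth locus of $\pi$. Write $H_2(X_s,A)$ for the
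rational homology of the mapping cone of $\iota_s$. These groups form a local system
on $S^*$, containing $H_2(X_s,\Q)$. As $\iota_s^*\omega_s=0$, a multivalued flat section
$\Theta$ has a well-defined period $P_\Theta(s):=\int_\Theta\omega_s$.

\begin{lemma}\label{lem:growth}
We have $P_\Theta(s)=\sum_i c_i(s)(\log t)^i$, a finite sum with each $c_i$
holomorphic on $S$.
\end{lemma}

\begin{proof}
Let $K=\Omega^\bullet_{\cX/S}(\log)$. The sheaves $R^q\pi_*K$ are locally free, and
their Gauss--Manin connections have logarithmic poles along $t=0$ with nilpotent
residue \cite{Ste}, \cite[Sec.~6]{IKN}. In particular $R^1\pi_*K=0$. Put
$$\mathcal H:=R^2\pi_*\,{\rm Cone}\big(K\to R\iota_*\Omega^\bullet_{A\times S/S}\big)[-1].$$
The relative de Rham cohomology of $A\times S$ is $\cO_S$ in degree $1$, with the
trivial connection, and vanishes in degree $2$. So there is an exact sequence of
sheaves with logarithmic connection
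$$0\to\cO_S\to\mathcal H\to R^2\pi_*K\to 0.$$
Thus $\mathcal H$ is locally free with nilpotent residue. Over $S^*$ it is dual to
the flat bundle $H_2(X_s,A)\otimes\cO$. The cocycle $(\omega,0)$ is a holomorphic
section of $\mathcal H$, and its pairing with a flat section of the dual has the
stated form.
\end{proof}

\begin{theorem}\label{thm:flat}
Let $\cX\to S$ be a Kulikov family and $\cR\subset\cX$ an effective divisor, all of
whose components dominate $S$. If $R_s$ is a constant cycle curve for very general
$s$, then $\cR$ is flat over $S$ near $0$.
\end{theorem}

\begin{proof}
Since $\cR$ is Cartier, it suffices to show that it contains no component of $X_0$.
Suppose it contains $V$. Replace $V$ by its normalization, and let $D\subset V$ be
the double locus. Then $\omega_0$ is a nonzero section of $\Omega^2_V(\log D)$.

{\it Step 1: A moving curve.} By Hironaka's flattening theorem \cite{Hir}, there is a
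smooth modification $S'\to S$ over which the strict transform $\cR'$ of $\cR$ is flat,
and in which the preimage of $0$ is a divisor. The map $\cR'\to\cR$ is onto. So for
some component $E$ of this divisor, a component $Z$ of $\cR'|_E$ dominates $V$. By
flatness, $Z\to E$ is a family of curves.

Near a general point of $E$, take a root of the equation of $E$, of order the
multiplicity of a divisor over $Z$ in the normalization of $\cR'$. Pull back and
normalize. We obtain a polydisc $B\times\Delta$ with coordinates $(b,u)$, a
generically finite map $h\colon B\times\Delta\to S$ with
$$h(b,0)=0,\qquad t\circ h=u^k e(b,u),\qquad k\geq 1,\quad e\textrm{ a unit},$$
and a proper family of curves $\mathcal T\to B\times\Delta$ mapping to $\cR$ over $h$,
finitely on each fiber. It is generically smooth along a component of $\{u=0\}$,
again called $Z$, on which the map to $V$ has generic rank $2$.

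Resolve $Z$ and recenter $B$ at a general point. Then $Z\to B$ becomes a smooth
family of compact curves with a divisor $\Sigma$, \'etale over $B$, such that
$Z\setminus\Sigma$ lies in the smooth locus of $\mathcal T\to B\times\Delta$ and maps
to $V\setminus D$. The pullback of $\omega_0$ has logarithmic poles along $\Sigma$.
Contracting it with local lifts of $\partial/\partial b_i$ tangent to $\Sigma$ gives a
$1$-form $\eta_i$ on the fiber $Z_0$, with at most simple poles on $\Sigma$. Because
$Z\to V$ has rank $2$ and does not contract $Z_0$, one of these forms, say $\eta_1$,
is nonzero.

A nonzero form with simple poles on a compact curve is not exact. Hence
$\int_\gamma\eta_1\neq0$ for the core $\gamma$ of some annulus
$A\subset Z_0\setminus\Sigma$. Lemma \ref{lem:annulus} extends $A$ to the nearby fibers
of $\mathcal T$. This gives holomorphic maps
$$g_{b,u}\colon A\to R_{h(b,u)},$$
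depending holomorphically on $(b,u)$.

{\it Step 2: Comparison with a family over $S$.} Apply Lemma \ref{lem:annulus} to
$g_{0,0}$ and the smooth locus of $\cX\to S$, and set $\iota=G(\cdot,0,\cdot)$. For small
$(b,u)$ we can write $g_{b,u}(a)=G(a,y(a,b,u),h(b,u))$ with $y$ holomorphic. Scaling $y$
by $[0,1]$ gives a cylinder in $X_{h(b,u)}$ from $\iota(\gamma)$ to $g_{b,u}(\gamma)$.
Let $I(b,u)$ be the integral of $\omega$ over it. This function is holomorphic on
$B\times \Delta$, and
\begin{equation}\label{eq:moves}
\frac{\partial I}{\partial b_1}(0,0)=\pm\int_\gamma\eta_1\neq0.
\end{equation}

Now restrict $u$ to a sector around the positive real axis. Since $H_1(X_s)=0$, there
is a flat class $\Theta\in H_2(X_s,A)$ with boundary $\gamma$. Adding the cylinder to
$\Theta$ gives a chain bounded by $g_{b,u}(\gamma)$, a loop which lifts to the
normalization of $R_{h(b,u)}$. By Lemma \ref{lem:rational}, at a very general $(b,u)$
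we have
$$P_\Theta(h(b,u))+I(b,u)=P_\alpha(h(b,u))\quad\textrm{for some }\alpha\in H_2(X_s,\Q).$$
There are countably many $\alpha$ and both sides are holomorphic, so a single $\alpha$
works for all $(b,u)$. By Lemma \ref{lem:growth} applied to $\alpha-\Theta$,
$$\textstyle I(b,u)=\sum_i c_i(h(b,u))\,\big(k\log u+\log e(b,u)\big)^i.$$
Let $u\to0$. The left side converges, and $c_i(h(b,u))=c_i(0)+O(u)$. This forces
$c_i(0)=0$ for $i\geq1$, and $I(b,0)=c_0(0)$ for all $b$. That contradicts
\eqref{eq:moves}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rec}]
Let $X_0$ be an $M$-quasipolarized Kulikov surface with a smoothing into $U$. Up to
${\rm Aut}^0(X_0)$, all of its $M$-quasipolarized smoothings are pulled back from one
Kulikov family $\cX\to S$, along arcs through $0$. This is standard deformation
theory \cite{Fri, KN, AE23}, and in Type I one takes the Kuranishi family of
$(X_0,M)$.

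In Types II and III it goes as follows. A smoothing determines a logarithmic
structure on $X_0$. These structures form a torsor under $(\C^*)^k$, where $k$ is the
number of connected components of the double locus. They are permuted transitively
by rescaling $t$ and, in Type II, by the $\C^*$-actions on the $k-1$ elliptic ruled
components. For a fixed structure, the logarithmic Kuranishi space is smooth over the
$t$-line. So is the locus $S$ where $M$ extends, since the nondegenerate space
$M\otimes\C$ injects into $H^1(\Omega^1_{X_0}(\log))$.

The divisors $R_s$ are defined for general $s\in S$, and their closure
$\cR\subset\cX$ is analytic. Indeed, the sections of a power of $L$ define a
meromorphic map from $S$ to a Hilbert scheme. It lifts to the finite cover of the
locus of K3 surfaces that records the $M$-quasipolarization, and there $R$ is
algebraic. By Theorem \ref{thm:flat}, $\cR$ is flat over $S$. Hence the flat limit of
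$R$ along any of the arcs is the fiber of $\cR$ over $0$.
\end{proof}

Corollary \ref{cor:flex} follows, since $R_{\rm flex}$ is a constant cycle curve
\cite[Sec.~2]{AE21}.

\begin{remark}
In Type I, Theorem \ref{thm:flat} is the rigidity of constant cycle curves, which is
how \cite{AE21} extends $R_{\rm flex}$ over $F_{2d}$. Theorem \ref{thm:rec} also gives
a common proof of recognizability for $R_{\rm rc}$ and for the fixed curves of
nonsymplectic involutions, which are constant cycle by \cite{Huy14}.
\end{remark}

\section{Elliptic Walls}\label{sec:walls}

Let $v\in L_{K3}$ be the class of $L$ and $\Lambda=v^\perp$, so that
$F_{2d}=\bD/\Gamma$. Fix a primitive isotropic $\delta\in\Lambda$. The lattice
$\Lambda_\delta=\delta^\perp/\delta$ has signature $(1,18)$. Let $\cC$ be its positive
cone, and $\cC^+$ the union of $\cC$ and its rational boundary rays. Choose an isotropic
$\delta^*\in\Lambda_\Q$ with $\delta\cdot\delta^*=1$, and identify
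$\Lambda_{\delta}\otimes\Q$ with $\{\delta,\delta^*\}^\perp$. Then $\bD$ is the tube domain
$\{{\rm Im}\,z\in\cC\}$, with period vector
\begin{equation}\label{eq:tube}
x(z)=\delta^*+z-\tfrac12z^2\,\delta.
\end{equation}
A Type III Kulikov model at this cusp, with monodromy invariant $\lambda\in\cC$, has
\begin{equation}\label{eq:orbit}
z(t)=z_0+\lambda\,\frac{\log t}{2\pi i}+o(1).
\end{equation}
Its relative dualizing sheaf has a generator $\omega_t$ with $\int_\delta\omega_t=1$,
and then $\int_\alpha\omega_t=x(z(t))\cdot\alpha$.

\begin{definition}
An {\it elliptic wall} is a hyperplane $\bar w^\perp$, where
$\bar w\in\Lambda_\delta\otimes\Q$ and $\bar w^2=-2d$.
\end{definition}

\begin{lemma}\label{lem:enough}
Every $19$-dimensional rational polyhedral cone $\Pi\subset\cC^+$ is contained in a
rational polyhedral cone $P\subset\cC^+$ bounded by finitely many elliptic walls.
\end{lemma}

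\begin{proof}
By Hasse--Minkowski, $-2d$ is rationally represented by $\Lambda_\delta$, and by
$\lambda_0^\perp/\lambda_0$ for each rational isotropic $\lambda_0$. So rational points
are dense in the corresponding real quadrics $\bar w^2=-2d$. Let $\mathbb S$ be the
sphere of boundary rays of $\cC$. The set $\Pi\cap\mathbb S$ is finite. We will cover
$\mathbb S\setminus\Pi$ by finitely many half-spaces $\{\bar w<0\}$, with
$\bar w^2=-2d$, which are disjoint from $\Pi$.

Let $\lambda_0$ span a ray in $\Pi\cap\mathbb S$. Choose
$\bar w_1,\dots,\bar w_{17}\in\lambda_0^\perp$ of square $-2d$ giving a basis of
$\lambda_0^\perp/\lambda_0$. The vectors $\pm\bar w_i+N\lambda_0$ have the same square,
and are nonnegative on $\Pi$ for $N\gg0$. The isotropic $\xi$ with
$\xi\cdot\lambda_0=1$ and all $|\xi\cdot\bar w_i|\leq N$ form a compact set. So these
$34$ half-spaces cover a punctured neighborhood of $\lambda_0$ in $\mathbb S$.

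What remains to be covered is a compact set disjoint from $\Pi$. Each of its points
is strictly separated from $\Pi\setminus 0$ by a real vector. That vector has negative
square, so it may be replaced by a rational vector of square $-2d$. Finitely many of
these suffice.

Let $P$ be the intersection of the complementary closed half-spaces. It is convex,
contains $\Pi$, and meets $\mathbb S$ in a finite set. Therefore
$P\subset\overline{\cC}$, and as $P$ is rational, $P\subset\cC^+$.
\end{proof}

\begin{lemma}\label{lem:lift}
Given an elliptic wall, there is $w\in\delta^\perp\subset\Lambda$ mapping to a nonzero
multiple of $\bar w$, such that the saturation $M$ of $\langle v,w\rangle$ in $L_{K3}$
represents $0$ but not $-2$.
\end{lemma}

\begin{proof}
Let $w_1$ lift a primitive vector of $\Q\bar w\cap\Lambda_\delta$ and put
$w=Nw_1+\delta$. Then $w$ is primitive, and for suitable $N$ we have
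$w^2=-2d\kappa^2$ with $\kappa>4d$ an integer. The vectors $\kappa v\pm w$ are isotropic.
Any element of $M$ is $(av+bw)/2d$ with $a,b\in\Z$. It has square $-2$ only if
$(b\kappa)^2-a^2=4d$, which would give $0<|b\kappa|\leq4d$.
\end{proof}

Fix such a $w$ for the rest of this section. A K3 surface with Picard lattice $M$ is
smooth and has two genus one fibrations, with fiber classes $f,f'$ and irreducible
fibers. Its transcendental Hodge structure is isogenous to that of either Jacobian
fibration \cite[Ch.~11]{Huy16}. So for a general $M$-polarized surface, both Jacobians
are general and both fibrations have $24$ nodal fibers. Choose an integer $n_w$ with
$$n_wL=af+bf',\qquad a,b\geq2\textrm{ integers}.$$

Let $X$ have Picard lattice $M$, and let $F\in|f|$ and $F'\in|f'|$ be nodal fibers. We
use the chains of Bryan and Leung \cite{BL}. Normalize $F$ by $\bP^1$, with $0,\infty$
over the node. Let $T_F\to F$ be the chain of $a$ such copies of $\bP^1$, with $\infty$
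on each glued to $0$ on the next. Define $T_{F'}\to F'$ likewise, with $b$ copies.

Pick $q\in F\cap F'$ and a smooth point $q'\in T_{F'}$ over $q$. Pick also smooth points
$q_1,q_2\in T_F$ over $q$, on the first and last components. A path from $q_1$ to $q_2$
maps to $(a-1)\ell$ or $a\ell$, where $\ell$ generates $H_1(F,\Z)$. Gluing $q'$ to $q_i$
gives two stable maps of genus zero
$$g_1\colon T_1\to X,\qquad g_2\colon T_2\to X,$$
both with image cycle $aF+bF'\in|n_wL|$.

\begin{lemma}\label{lem:deform}
Each $g_i$ deforms to every nearby polarized K3 surface. If $R$ is recognizable and
its support contains $R_{\leq n_w}$, then these deformations map into $R$, and
$F\cup F'\subset R$.
\end{lemma}

\begin{proof}
Each component of $T_i$ maps birationally to its image, and at each node the two
branches map to different local branches of $F\cup F'$. So $g_i$ is isolated among
stable maps to $X$ \cite[Lem.~2.6]{LL}. The space of stable maps of class $n_wL$ over
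the $19$-dimensional Kuranishi space of $(X,L)$ has dimension at least $19$ at every
point \cite[proof of Thm.~19]{BHT}. Hence a component through $g_i$ maps finitely onto
a neighborhood of $[X]$. On very general surfaces the images lie in $R_{\leq n_w}$, and
lying in the flat family $R$ is a closed condition.
\end{proof}

The remaining task of this section is to show that the loop $\ell$ survives in a
stable limit. We first need an estimate.

\begin{lemma}\label{lem:small}
Let $X\to(C,0)$ be a Kulikov model, and $\Phi\subset X_0$ a compact curve containing
no double curve or triple point. Then $\Phi$ has a neighborhood $\mathcal N\subset X$
such that $\int_{\alpha_t}\omega_t\to0$ as $t\to0^+$, for every continuous family of
classes $\alpha_t\in H_2(\mathcal N\cap X_t)$.
\end{lemma}

\begin{proof}
The curve $\Phi$ meets the double locus in a finite set $Q$. Take coordinates centered
at a point of $Q$, with $t=y_1y_2$ and $\omega=\varphi\,dy_3\wedge d\log y_1$. On the
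fibers, $\omega=d\theta$, where $\theta=\big(\int_0^{y_3}\varphi\,dy_3\big)\,d\log y_1$.
Using cutoff functions $\chi$, put $\omega'=\omega-\sum_Qd(\chi\theta)$. This is a smooth,
fiberwise closed $2$-form near $\Phi$. It vanishes on a union $\mathcal B$ of small balls
around $Q$, and has the same periods as $\omega$ for $t\neq0$.

Outside $\mathcal B$, the map $X\to C$ is a submersion along $\Phi$. Let $\mathcal N$ be the
union of $\mathcal B$ and a regular neighborhood of $\Phi\setminus\mathcal B$ on which the
family is differentiably trivial. By excision, the groups
$H_2(\mathcal N_t,\mathcal B_t)$ are constant in $t$, including $t=0$. Hence
$\int_{\alpha_t}\omega_t\to\int_{\alpha_0}\omega'_0$ for a class $\alpha_0$ in
$H_2(\mathcal N_0,\mathcal B_0)=H_2(\Phi,Q)$. This group is generated by the components
of $\Phi$. On each of them $\omega_0$ restricts to zero. Also $\theta$ has no residues
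there, because its coefficient vanishes at $Q$. So $\int_{\alpha_0}\omega_0'=0$.
\end{proof}

\begin{definition}
A Type III degeneration of $M$-polarized K3 surfaces over an algebraic curve is
{\it generic} if both fibrations have $24$ nodal fibers for small $t\neq0$, and no
nonzero $\alpha\in M^\perp$ satisfies $\int_\alpha\omega_t\to0$ as $t\to 0^+$.
\end{definition}

The very general fiber then has Picard lattice $M$. Generic degenerations exist with
monodromy invariant on any given rational ray $\R_{>0}\lambda\subset\cC\cap\bar w^\perp$.
To see this, take a toroidal compactification of $F_M$ containing the ray, and a
general curve through a very general point of the corresponding boundary divisor. By
\eqref{eq:tube} and \eqref{eq:orbit}, the period of $\alpha$ is unbounded unless
$\alpha\perp\delta,\lambda$. In that case it tends to $(\delta^*+z_0)\cdot\alpha$, which is
nonzero for very general $z_0$.

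Recall that a {\it stable model} $(\oX,\oR)\to(C,0)$ has $K_{\oX}\sim0$, with $\oR$ ample and
$(\oX,\oX_0+\epsilon\oR)$ log canonical. After a base change, it receives a crepant
birational morphism from a Kulikov model \cite[Thm.~3.12]{AET}, \cite[Sec.~3]{AE23}.

\begin{proposition}\label{prop:loop}
Let $(\oX,\oR)\to(C,0)$ be a stable model of a generic degeneration. Suppose that for
$t\neq0$, the curve $\oR_t$ contains the nodal fibers $F_1,\dots,F_{24}\in|f|$. Then for
some $i$, the generator $\ell_i$ of $H_1(F_i)$ specializes to a nonzero class in
$H_1(\oR_0,\Q)$.
\end{proposition}

\begin{proof}
We make base changes freely, and use rational coefficients. Let $\mathcal F$ be the
closure of $\sum F_i$ in whichever model is under consideration.

{\it Step 1: Extending the fibration.} The threefold $\oX$ has canonical singularities.
Take a small $\Q$-factorialization and run the $(K+\epsilon\mathcal F)$-MMP over $C$. The
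$\mathcal F$-negative curves lie in the one-dimensional set $\mathcal F_0$, so each step is a
flop. By termination and abundance for threefolds \cite{KM, KMM}, we reach a model $Y$
on which $\mathcal F$ is semiample and $(Y,Y_0+\epsilon\mathcal F)$ is log canonical. It gives
a fibration $Y\to B$ over a normal surface with $B_t=\bP^1$, and $\mathcal F$ is the
preimage of $24$ sections $b_i\colon C\to B$. For $b=b_i(0)$, the fiber $Y_b\subset\mathcal F$
is a curve containing no log canonical center of $(Y,Y_0)$.

For a proper birational morphism $\mu$ between varieties with rational singularities,
the exponential sequence gives $R^1\mu_*\Z=0$. Thus $H_1(\mu^{-1}K)=H_1(K)$ for any compact
subvariety $K$. Also, an inclusion of compact curves is injective on $H_1$. So each
small morphism occurring above is injective on $H_1(\mathcal F_0)$. It therefore suffices
to find $i$ with $\ell_i\neq0$ in $H_1(Y_{b_i(0)})$.

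The model $Y$ is stable for a general ample divisor, so we may choose a Kulikov model
$X\to Y$. Let $p\colon X\to B$ be the composition. For $b=b_i(0)$, the fiber $X_b$ contains
no stratum of $X_0$, since strata map onto log canonical centers.

The map $B\to C$ is smooth at $b$. Indeed, a surface germ $\Sigma\subset X$ transverse to
$X_b$ at a general point is smooth over $C$ and finite over $(B,b)$. By the trace,
$\cO_{B_0,b}$ is a direct summand of the regular ring $\cO_{\Sigma_0}$, so $B_0$ is normal
at $b$.

{\it Step 2: Zeros of the $j$-invariant.} Let $J\colon B\dashrightarrow\bP^1$ be the
$j$-invariant of $p$. We claim $J$ does not vanish identically on a component $B'$ of
$B_0$. The general fiber of $p$ over $B'$ is a connected nodal curve with trivial
dualizing sheaf. If it is singular, then $J=\infty$ along $B'$. If it is smooth, one
component $V\subset X_0$ is a genus one fibration over the normalization of $B'$, and the
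double locus of $V$ is vertical. In Type III this locus is a cycle of rational curves.
So $V$ has a fiber of multiplicative type, and $J|_{B'}$ has a pole. This proves the
claim.

On $B_t$ the function $J$ has degree $24$, and its zeros have order divisible by $3$.
Hence the zero divisor of $J$ meets $B_0$ in at most $8$ points.

{\it Step 3: Away from these points the loop survives.} Suppose $b=b_i(0)$ is not on the
zero divisor. Then $1/J$ is holomorphic at $b$ and vanishes there. So over a small
bidisc around $b$, the smooth fibers $E$ have large $|J|$. Each has a distinguished
primitive $1$-cycle, well-defined up to sign, namely the shortest one.

The local fundamental group of the complement of $B_0\cup\bigcup b_k(C)$ is generated by
meridians. The fibers over general points of these curves are semistable, so the
meridians act unipotently. They therefore fix the distinguished cycle, and hence a
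nonzero class in $H^1(E)$. Apply the local invariant cycle theorem
\cite[Cor.~6.2.9]{BBD} to a projective resolution of $Y$. It shows that this class comes
from $H^1(Y_b)$, the cohomology of a neighborhood of $Y_b$. The extended class is
nonzero on $F_i$, because it is nonzero on the smooth fibers near $F_i$. Thus
$\ell_i\neq0$ in $H_1(Y_b)$.

{\it Step 4: Counting.} Suppose no $\ell_i$ survives. By Steps 2 and 3, the $24$ points
$b_i(0)$ take at most $8$ values, so three of them coincide at some $b$. Let $\mathcal N$ be
the neighborhood of $X_b$ given by Lemma \ref{lem:small}. For small $t>0$, choose
continuously a closed disc in $B_t$ near $b$ containing exactly three of the $b_i(t)$,
with preimage $X_t'\subset\mathcal N$.

Up to homotopy, $X_t'$ is a torus with three $2$-cells attached, so $b_2(X_t')\geq2$. Its
complement in $X_t$ is a torus with $21$ cells attached along vanishing cycles. These
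cycles are not all parallel, since otherwise the thimbles would give a negative
definite lattice $A_{20}\subset L_{K3}$. Hence
$H_3(X_t,X_t')=H^1(X_t\setminus X_t')=0$, and $H_2(X_t')$ injects into
$f^\perp=\Q f\oplus M^\perp_\Q$. Some class in its image has a nonzero component in
$M_\Q^\perp$. Its period tends to $0$ by Lemma \ref{lem:small}, which contradicts
genericity.
\end{proof}

\section{Toroidality}\label{sec:tor}

We recall what is needed about semifans \cite{Loo}, \cite[Sec.~5]{AE23}. A semifan gives,
for each $\delta$, a decomposition of $\cC^+$ into convex cones, invariant under the
stabilizer $\Gamma_\delta$. Its cones meet any rational polyhedral subcone of $\cC^+$ in
rational polyhedral cones. If all the cones are finitely generated, the semifan is a
fan and the compactification is toroidal. A $19$-dimensional cone $\sigma$ corresponds to
a single boundary point. This point is the limit of $z\in\bD$ as ${\rm Im}\,z\to\infty$
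within any closed cone contained in ${\rm int}(\sigma)\cup0$.

\begin{proposition}\label{prop:wall}
Let $\bar w^\perp$ be an elliptic wall, and $R$ a recognizable divisor whose support
contains $R_{\leq n_w}$. Then $\bar w^\perp$ does not meet the interior of any
$19$-dimensional cone of $\fF_R$.
\end{proposition}

\begin{proof}
Suppose it meets the interior of $\sigma$, at a rational vector $\lambda$. Choose a closed
convex cone $\tau\subset{\rm int}(\sigma)\cup0$ with $\lambda\in{\rm int}(\tau)$, and put
$$\Omega:=\{z\,\big{|}\,{\rm Im}\,z\in r\lambda+{\rm int}(\tau)\}\subset\bD.$$
As $r\to\infty$, the stable pairs $(X_z,\epsilon R_z)$ for $z\in\Omega$ converge to a single
pair $(X_o,\epsilon R_o)$. Let $(U,o)$ be an analytic orbifold chart of the stack of stable
pairs at this point, with family $\cR\subset\cX\subset\bP^N\times U$. Since $\Omega$ is simply
connected, for $r\gg0$ its classifying map lifts to $U$. Below we shrink $U$ and
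increase $r$ as needed.

{\it Step 1: A $1$-form near $R_o$.} Take a generic degeneration of $M$-polarized surfaces
with monodromy invariant in $\R_{>0}\lambda$. Its periods $z(t)$ lie in $\Omega$ for small $t$,
so its stable model is pulled back from $\cX$. By Lemma \ref{lem:deform} and Proposition
\ref{prop:loop}, there is a nodal fiber $F\subset R_{z(t)}$ whose loop $\ell$ is nonzero in
$H_1(R_o,\Q)$.

Let $R_o^\circ$ be the locus where both $X_o$ and the reduced curve $R_o$ are smooth. It has
finite complement in $R_o$, because $R_o$ contains no double curve. So
$H_1(R_o^\circ)=H^1_c(R_o^\circ)$ surjects onto $H^1(R_o)$. Hence some simple closed curve
$\gamma\subset R_o^\circ$ has $\gamma\cdot\ell\neq0$.

Choose a neighborhood $W=\gamma\times(-2,2)\times\{|y|<1\}$ of $\gamma$ in $X_o$, in which
$R_o=\{y=0\}$. A tubular retraction in $\bP^N$ identifies $W$ with open sets $W_u$ of the
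nearby fibers, and we may assume $R_u\cap W_u\subset\{|y|<\frac12\}$. Let $\rho$ be a smooth
function of the second coordinate, equal to $0$ below $-1$ and to $1$ above $1$. Extended
by zero, $\eta:=d\rho$ is a closed $1$-form on a neighborhood of $\cR$. It is dual to
$\gamma$, so $\int_\ell\eta\neq0$.

{\it Step 2: A class attached to a stable map.} Let $X_z$ be smooth, and let
$g\colon T\to R_z$ be a genus zero stable map whose class is a multiple of $L$. As $T$ is
simply connected, $g^*\eta=d\phi$ for a function $\phi$, unique up to a constant. The current
$\beta\mapsto\int_T\phi\,g^*\beta$ has boundary compactly supported in $W_z$. It defines a class
$$c(g)\in H_2(X_z,W_z;\R)/\R L.$$
Normalize $\phi$ to be congruent to $\rho\circ g$ modulo $\Z$. Then $c(g)$ is also represented by
the integral chain $g_*(\lfloor\phi+s\rfloor\, T)$, for general $s\in(0,1)$. Thus $c(g)$ is
locally constant in families of stable maps. Since $W$ retracts to a circle, the
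classes with zero boundary form the subspace $H_2(X_z,\R)/\R L=\Lambda_\R$.

{\it Step 3: Closed combinations are multiples of $\delta$.} Let $\Omega^\circ\subset\Omega$ be the
complement of a proper analytic subset, over which $X_z$ is smooth and the normalizations
of the components of $R_z$ vary locally in smooth families. It is connected. Let
$\nu_k\colon\bP^1\to R_z$ be normalizations of rational components, at some
$z\in\Omega^\circ$. We claim:
\begin{equation}\label{eq:claim}
\textstyle\textrm{if }\alpha=\sum_k m_k\,c(\nu_k)\textrm{ has zero boundary, then }\alpha\in\R\delta.
\end{equation}
By transport along paths, the same $\alpha\in\Lambda_\R$ has such an expression, with the same
$m_k$, at every point of $\Omega^\circ$. Let $\theta$ be a primitive of $\omega$ on $W_z$. Since
$\nu_k^*\omega=0$, Stokes' theorem gives
\begin{equation}\label{eq:stokes}
\int_\alpha\omega=\pm\sum_km_k\int_{\bP^1}\nu_k^*(\eta\wedge\theta).
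\end{equation}

Consider a degeneration $z=z_1+\lambda'\log t/2\pi i$, with $z_1\in\Omega^\circ$ and
$\lambda'\in{\rm int}(\tau)$ integral and sufficiently divisible. Its stable model is pulled
back from $\cX$ and is crepant to a Kulikov model. So the form $\omega_t$ with
$\int_\delta\omega_t=1$ extends over $t=0$ on $W$. Using the homotopy operator of a retraction
$W\to\gamma$, we get primitives $\theta_t$ which are uniformly bounded on
$\cR\cap{\rm supp}\,\eta$. The curves $R_z\subset\bP^N$ have bounded area, so \eqref{eq:stokes}
shows that $x(z)\cdot\alpha$ is bounded as $t\to0$. By \eqref{eq:tube}, first
$\alpha\cdot\delta=0$ and then $\alpha\cdot\lambda'=0$. The vectors $\lambda'$ span
$\Lambda_\delta\otimes\R$, and \eqref{eq:claim} follows.

{\it Step 4: The contradiction.} Return to the degeneration of Step 1, at a small $t$ where
the Picard lattice is $M$. Form $g_1,g_2$ from $F$ and any nodal fiber $F'\in|f'|$. Choose the
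functions $\phi_1,\phi_2$ to agree on $T_F$. On $T_{F'}$ they then differ by the constant
$\phi_1(q_1)-\phi_1(q_2)$, which is a nonzero multiple of $\int_\ell\eta$. Therefore
$$c(g_1)-c(g_2)=\big(\phi_1(q_1)-\phi_1(q_2)\big)\,bf'.$$
Modulo $L$, this is a nonzero multiple of $w$.

By Lemma \ref{lem:deform}, $g_1$ and $g_2$ deform to maps into $R_z$, for a very general nearby
$z\in\Omega^\circ$. The classes $c(g_i)$ are unchanged. Each component of a deformed map is
contracted or covers some $\nu_k$, so each $c(g_i)$ is an integer combination of the
$c(\nu_k)$. Now \eqref{eq:claim} gives $w\in\R\delta$, which is false because $w^2<0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tor}]
There are finitely many $\delta$ modulo $\Gamma$. For each, reduction theory \cite{AMRT} gives
a rational polyhedral cone $\Pi$ with $\Gamma_\delta\Pi=\cC^+$. Let $P\supset\Pi$ be as in Lemma
\ref{lem:enough}. Define $n_0$ as the maximum of $n_w$ over the finitely many elliptic walls
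bounding these cones $P$.

Let $R$ be as in the theorem, and $\sigma$ a $19$-dimensional cone of $\fF_R$. After a
translation by $\Gamma_\delta$, its interior meets $\Pi$. By Proposition \ref{prop:wall}, that
interior meets none of the walls of $P$. Hence $\sigma\subset P$, and $\sigma=\sigma\cap P$ is
finitely generated. Every other cone is a face of such a $\sigma$, so $\fF_R$ is a fan.

Finally, $R_{\leq n}$ and $R_{\rm flex}+R_{\leq n}$ are constant cycle curves, since all their
points have the Beauville--Voisin class. They are recognizable by Theorem \ref{thm:rec}.
\end{proof}

\begin{remark}
Proposition \ref{prop:wall} shows more. Given finitely many $\Gamma$-orbits of elliptic walls,
the fan of $R_{\leq n}$ refines the decomposition they define for all $n\gg0$. So it dominates
the corresponding arrangement compactification of Looijenga \cite{Loo}. The argument does
not treat other rational hyperplanes, and it gives no information about small $n$.
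\end{remark}

\begin{question}
Is every toroidal compactification of $F_{2d}$ dominated by the normalization of
$\oF_{2d}^{R_{\leq n}}$ for some $n$? For which $d$ does $R_{\rm rc}$ or $R_{\rm flex}$ alone give a
fan?
\end{question}

\end{document}
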